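# Smooth adic spaces and Artin stacks satisfy v-descent over perfectoid spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth Artin $n$-stacks over perfectoid spaces satisfy effective v-descent, for all $n\ge 0$ and in every characteristic. In particular, a quasi-compact quasi-separated smooth adic space with a v-descent datum descends, étale-locally on the base, to a smooth adic space. We deduce that every analytic Artin stack is a v-stack. This extends the comparison of étale and v-torsors (Heuer) and of étale and v-gerbes (Long–Wang–Wu–Yi) to coefficients in arbitrary Artin stacks.

## 1. Introduction

Which geometric objects over a perfectoid space can be constructed v-locally? The best results known to me are the following.

* Separated étale morphisms satisfy v-descent (Scholze [Sch, Prop. 9.7]).
* So do vector bundles (Kedlaya–Liu [KL, Thm. 3.5.8]) and perfect complexes ([ALB], [LNRZ, App. C]).
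* If $G$ is a rigid group over a field $K\supset\mathbb Q_p$, étale and v-torsors under $G$ agree on perfectoid spaces. If $G$ is commutative, so does cohomology in all degrees (Heuer [H1, Thm. 1.1]). There are versions for perfectoid families of smooth spaces [H2], [LH], and for commutative relative groups over $\mathbb Q_p$ [HX].
* For such $G$, étale and v-gerbes with trivial band agree (Long–Wang–Wu–Yi [LWWY]).
* Analytic $p$-divisible groups over $\mathbb Q_p$ satisfy v-descent (Gerth [Ge]).

All these results concern étale objects, linear objects or groups. We show that smoothness is enough.

A morphism is *smooth* if it is locally étale over a relative ball. For a perfectoid space $T$, let $\mathrm{Art}_0(T)$ be the category of quotients of smooth adic $T$-spaces by étale equivalence relations. Let $\mathrm{Art}_n(T)$ be the $\infty$-category of smooth Artin $n$-stacks over $T$. Precise definitions are in §2. No base field is assumed.

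**Theorem A.**

1. For every $n\geq0$, the functor $T\mapsto \mathrm{Art}_n(T)$ is a sheaf of $\infty$-categories for the v-topology on perfectoid spaces.
2. Let $S'\to S$ be a v-cover of affinoid perfectoid spaces, and let $Y'$ be a qcqs smooth adic space over $S'$ with a descent datum. The descended object becomes a qcqs smooth adic space over some étale cover of $S$. If $S$ is strictly totally disconnected, it is a smooth adic space over $S$.

Étale quotients are allowed for the same reason that algebraic spaces are allowed in algebraic geometry. I do not address whether the étale cover in (2) can be omitted for separated $Y'$.

By an *Artin stack* over an adic space $B$ we mean an étale stack that receives an $n$-smooth surjection from an adic space over $B$, for some $n$. It need not be smooth, separated or of finite type over $B$. Rigid analytic Artin $n$-stacks give examples, by means of a presentation and étale sheafification.

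**Theorem B.** Let $\mathcal X$ be an Artin stack over $B$, let $S$ be a perfectoid space over $B$, and let $U\to S$ be smooth. Then $T\mapsto\mathcal X(U\times_ST)$ is a v-sheaf on perfectoid spaces over $S$. In particular, $T\mapsto \mathcal X(T)$ is a v-stack.

**Corollary C.** Let $S$ be a perfectoid space.

1. For every smooth adic group $G\to S$, étale and v-torsors under $G$ agree. If $G$ is commutative, then $H^j_{\text{ét}}(S,G)=H^j_v(S,G)$ for all $j$.
2. Suppose that $S$ lies over $\mathbb Q_p$. A gerbe on $S_v$ that is v-locally the classifying stack of a smooth adic group has an object étale-locally on $S$.
3. The étale stackifications of the moduli functors of smooth proper adic spaces, and of abeloid varieties, are v-stacks.

Part (1) extends Heuer's theorem to characteristic $p$ and to arbitrary smooth families of groups. Part (2) contains the local triviality theorem on which [LWWY] rests. Here the band is arbitrary, the group may vary, and its centre need not be smooth. Section 8 gives the versions of Theorems A and B over relative Fargues–Fontaine curves.

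**Method.** Write $S'$ as a limit of spaces $T^i$ that have étale-local sections over $S$. We approximate a chart defined over $S'$ by a chart defined over some $T^i$, and then restrict along a section. The approximation is a nonlinear equation on a hypercover. To solve it, we rescale the germ of the stack until it is congruent to $\prod_jK(\mathbb G_a,j)^{a_j}$ modulo a high power of a pseudo-uniformiser. Newton's method then needs only a uniform bound on the torsion in the cohomology of $\mathcal O^+$.

The approximation of v-covers comes from Scholze [Sch] and Heuer [H1]. The iteration is in the tradition of Elkik [El], Kedlaya–Liu and Heuer. The modification of simplicial presentations in Lemma 7 follows Pridham [Pr].

## 2. Spaces and stacks

Sheaves take values in $\infty$-groupoids. We use cutoff cardinals as in [Sch, §4].

A *space over* an affinoid perfectoid $T$ is a quasi-separated smooth adic space over $T$. We use two standard facts.

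**(S1)** Spaces are sousperfectoid, hence stably uniform. Their sheaves of relative differentials are vector bundles compatible with base change. A map $f$ of spaces over $T$ is smooth (resp. étale) if and only if $f^*\Omega\to\Omega$ is injective (resp. bijective) on every fibre [FS, §IV.4.1].

**(S2)** Smooth maps of spaces are open, and surjective ones have sections étale-locally.

For the second assertion of (S2), reduce to a rational subset of a ball. It has a section over every geometric point $\mathrm{Spa}(C,C^+)$ onto which it surjects [Sch, Lemma 9.5]. Approximate the coordinates of this section on an étale neighbourhood.

### The site

For an adic space $S$, let $\mathcal C_S$ be the category of pairs $U/T$, where $T$ is an affinoid perfectoid space over $S$ and $U$ is a space over $T$. Morphisms are commutative squares. An *étale cover* is a family $\{U_j/T_j\to U/T\}$ in which all $T_j\to T$ and $U_j\to U$ are étale and the $U_j$ cover $U$. The *v-topology* is generated by the étale covers and the maps $U_{T'}/T'\to U/T$ with $T'\to T$ surjective.

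We work in the $\infty$-topos of étale sheaves on $\mathcal C_S$. "Surjection" means effective epimorphism in this topos. We write $U$ for the sheaf attached to $U/T$, and $F_T$ for the restriction of $F$ to $\mathcal C_T$. Unadorned products are over $S$.

Two observations will be used without comment.

* If $V\to U$ is a map of spaces over $T$ and $W\to U$ is a map in $\mathcal C_S$, then $U$-maps of sheaves $W\to V$ are the same as $U$-maps of adic spaces.
* If $T_1\to T$ is étale and $U$ is a space over $T_1$, then $U/T_1\to U/T$ induces an isomorphism of sheaves. Indeed, this map and its diagonal are covers.

**Definition.** Let $F\to G$ be a map of sheaves. Each condition below is imposed on $Z=F\times_GU$ for every map $U\to G$ from an object of $\mathcal C_S$. The map is

* an *open immersion* if $Z$ is an open subspace of $U$;
* *étale* if $Z$ receives a surjection from a space étale over $U$, and $Z\to Z\times_UZ$ is an open immersion;
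* *$0$-smooth* if $Z$ receives an étale surjection from a space smooth over $U$;
* *$n$-smooth*, for $n\ge1$, if $Z$ receives an $(n-1)$-smooth surjection from a space smooth over $U$.

*Smooth* means $n$-smooth for some $n$. An *atlas* is a smooth surjection from a space. The category $\mathrm{Art}_n(S)$ consists of the sheaves that are $n$-smooth over the final object.

These notions have the usual formal properties of geometric stacks [Si].

**(F1)** Each class is stable under composition and base change, and membership can be checked after base change along a surjection. Open immersions are the étale monomorphisms. Étale maps are $0$-smooth, and $n$-smooth maps are $n$-truncated and $(n+1)$-smooth. A termwise étale map of finite diagrams induces an étale map of limits.

**(F2)** Let $f\colon F\to G$ be a map in $\mathrm{Art}_n(T)$, and choose atlases $P\to G$ and $Q\to F\times_GP$. Then $f$ is smooth if and only if $Q\to P$ is a smooth map of adic spaces. In that case $f$ is $n$-smooth, and it is $(n-1)$-smooth if $n\geq 1$ and $F\in\mathrm{Art}_0(T)$. If $n=0$ and the atlases are étale, $f$ is étale if and only if $Q\to P$ is.

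Both follow by induction on $n$. The geometric input is that a map of spaces is smooth if it becomes smooth after precomposition with a smooth surjection, which follows from (S1). The bound $n-1$ holds because $F\times_GP\in\mathrm{Art}_{n-1}(T)$ when the atlas $P\to G$ is $(n-1)$-smooth.

By (F2) and (S1), smoothness of $f$ can be checked after a v-cover of $T$. So can étaleness when $n=0$. A smooth map to a space has an open image, whose formation commutes with base change.

## 3. Analytic lemmas

Fix an affinoid perfectoid space $S$ and a pseudo-uniformiser $\varpi$ on $S$ with $\varpi^p\mid p$.

A space $W$ over $T$ is *basic* if it is given with coordinates $z\colon W\to\mathbb B^d_T$ that are a composite of rational embeddings and finite étale maps. Then $\mathcal O^+(W)$ is open and bounded in $\mathcal O(W)$, and $\mathcal O^+(\mathbb B^r_W)=\mathcal O^+(W)\langle x_1,\dots,x_r\rangle$. Every étale cover of $W$ is refined by a *basic étale cover*: a surjective étale map from a basic space whose coordinates are pulled back from $W$.

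Let $T^\infty=\varprojlim T^i$ be a cofiltered limit of affinoid perfectoid spaces over $S$. We let $0$ denote an index, which we may increase at any time. For an object $W^0$ over $T^0$, we write $W^i$ and $W^\infty$ for its base changes. Let $W^0$ be a quasi-compact space over an affinoid perfectoid $T^0$-space. The following facts are standard; see [Sch, Prop. 6.5, Lemma 11.22, Prop. 11.23, Lemma 15.6].

* **(L1)** $|W^\infty|=\varprojlim|W^i|$. Hence an open subset of $W^0$ that contains the image of $W^\infty$ contains the image of some $W^i$.
* **(L2)** The category of qcqs étale spaces over $W^\infty$ is the colimit of the corresponding categories for the $W^i$.
* **(L3)** If $W^0$ is basic, $\varinjlim\mathcal O^+(W^i)$ has dense image in $\mathcal O^+(W^\infty)$. Every basic space over $T^\infty$ comes from a basic space over some $T^i$.

Statements (L1) and (L2) hold for any cofiltered limit of spatial diamonds.

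By (L1), conditions such as $|f|\le|\varpi|^a$ or $f\neq0$ hold at a finite level once they hold in the limit. By (S1) and (F2), the same is true for smoothness of a map from a quasi-compact space to an object of $\mathrm{Art}_n$, and for étaleness when $n=0$.

**Lemma 1.** Let $S'\to S$ be a v-cover by an affinoid perfectoid space. Then $S'=\varprojlim T^i$, where each $T^i\to S$ has a section over some étale cover of $S$.

*Proof.* By tilting, assume that the characteristic is $p$. Write $S=\mathrm{Spa}(R,R^+)$ and $S'=\mathrm{Spa}(R',R'^+)$. A finite subset $J\subset R'^+$ defines a map $S'\to\mathbb B^J_S$. Let the $T^i$ be the perfections of the rational subsets of the $\mathbb B_S^J$ that contain the image of $S'$. They have étale-local sections by (S2).

Both $S'$ and $\varprojlim T^i$ are subfunctors of the perfectoid ball with coordinates $x_r$ for $r\in R'^+$, and the first is contained in the second. An element of the kernel of the surjection $R^+[x_r^{1/p^\infty}]\to R'^+$ is bounded on $\varprojlim T^i$ by every power of $|\varpi|$, so it vanishes there. Thus the two subfunctors agree. ∎

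**Lemma 2.** Let $Y\to W$ be a smooth map of spaces, with $W$ quasi-compact. Let $s$ be a section, and let $x\colon Y\to\mathbb A^r_W$ be étale with $x\circ s=0$. For $e\gg0$, the map $x$ has a section over $\varpi^e\mathbb B^r_W$ extending $s$. These sections are open immersions, and their images form a basis of neighbourhoods of $s(W)$.

*Proof.* We may assume that $Y$ is quasi-compact. As diamonds, $W=\varprojlim_e\varpi^e\mathbb B^r_W$. Apply (L2) and (L1). A section of an étale map is an open immersion. ∎

**Lemma 3.** Let $q\colon V\to V'$ be a map of basic spaces over $T$ that is compatible with their coordinates $z$. The graph of $q$ has an open neighbourhood in $V\times_TV'$ with the following property: every $T$-map $V\to V'$ whose graph lies in it is of the form $q\circ h$, with $h$ an automorphism of $V$.

*Proof.* Apply Lemma 2 to $\mathrm{pr}_1\colon V\times_TV\to V$, the diagonal, and $x=z\circ\mathrm{pr}_2-z\circ\mathrm{pr}_1$. We obtain a map $a\colon\varpi^e\mathbb B^d_V\to V$ with $a(0,v)=v$ and $z(a(x,v))=z(v)+x$.

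For $\xi\in\varpi^{e+1}\mathcal O^+(V)^d$, put $h_\xi(v)=a(\xi(v),v)$. If $f\in\mathcal O^+(V)$, then $a^*f\in\mathcal O^+(V)\langle x/\varpi^e\rangle$ has constant term $f$. Hence $h_\xi^*f\equiv f \bmod\varpi$. By completeness, $h_\xi$ is an automorphism.

The map $(x,v)\mapsto(v,q\,a(x,v))$ is a section of the étale map $V\times_TV'\to\mathbb A^d_V$ over a ball, so it is an open immersion. The image of $\varpi^{e+1}\mathbb B^d_V$ is the required neighbourhood. ∎

Let $G_\bullet$ be a semi-simplicial object over $Z$. For a subcomplex $K\subset\Delta^k$, write $G(K)$ for the limit of the $G_{\dim\sigma}$ over the nonempty faces $\sigma$ of $K$, formed over $Z$. Thus $G(\partial\Delta^0)=Z$. To extend a $(k-1)$-truncated semi-simplicial object by one degree is to choose an object over $G(\partial\Delta^k)$.

Fix a v-cover $S'\to S$ by an affinoid perfectoid space, and a basic space $X$ over $T^0$. An *$m$-hypercover* of $X$ is a semi-simplicial object $(W_k)_{k\le m}$ over $X$ such that:

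* $W_k$ is basic over $T^0\times S'^{\,k+1}$, with coordinates pulled back from $X$, and the face maps lie over the projections;
* $W_0\to X\times S'$ and the maps $W_k\to W(\partial\Delta^k)$, for $k\geq1$, are étale covers.

This is a truncated hypercover for the v-topology. Hence $F(X)=\varprojlim F(W_\bullet)$ for every $n$-truncated v-sheaf $F$, provided $m\ge n+1$ [Lu, §A.5].

**Lemma 4 (uniform acyclicity).** For every affinoid perfectoid $T\to T^0$, the sequence
$$0\to\mathcal O(X_T)\to\mathcal O(W_{0,T})\to\dots\to\mathcal O(W_{m,T})$$
is exact. There is an integer $c\geq0$, independent of $T$, such that $\varpi^c$ kills $H^j(\mathcal O^+(W_{\bullet,T}))$ for $0<j<m$.

*Proof.* For a basic space $W$, adjoin all $p$-power roots of the coordinates. This gives an affinoid perfectoid space $\widetilde W$, with
$$\mathcal O(\widetilde W)=\widehat{\bigoplus}_{\gamma\in(\mathbb Z[1/p]\cap[0,1))^d}\ \mathcal O(W)z^\gamma .$$
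The projection to the summand $\gamma=0$ is functorial for maps that respect the coordinates. Now $\widetilde W_{\bullet,T}\to\widetilde X_T$ is a truncated v-hypercover of affinoid perfectoid spaces, and $\mathcal O$ is v-acyclic on such spaces [Sch, Thm. 8.7, Prop. 8.8]. Our sequence is therefore a retract of an exact one. For each fixed $T$, the open mapping theorem gives a constant $c$.

Suppose that no $c$ works for all $T$. For each $c$, choose $T_c$ for which it fails. Put $R^+=\prod_c\mathcal O^+(T_c)$ and $T=\mathrm{Spa}(R^+[1/\varpi],R^+)$. This is an affinoid perfectoid space over $T^0$ in which every $T_c$ is open and closed. The complex for $T_c$ is a direct summand of the complex for $T$. So the constant for $T$ works for all $T_c$, a contradiction. ∎

It follows that **every adic space $Y$ over $S$ defines a v-sheaf** $U/T\mapsto\mathrm{Hom}_S(U,Y)$. Indeed, for a v-cover $T'\to T$, the space $|U|$ is the topological coequaliser of $|U_{T'\times_TT'}|\rightrightarrows|U_{T'}|$ [Sch, §12]. This reduces the claim to affinoid $Y$ and basic $U$. There it follows from Lemma 4, since membership in $\mathcal O^+$ is a pointwise condition.

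The next lemma says that a germ of a chart can be spread out to a finite level without changing its isomorphism class.

**Lemma 5.** Let $W^0$ be basic over an affinoid perfectoid $T^0$-space, and let $M^0\to W^0$ be smooth. Let $Q\to M^\infty$ be smooth, with $Q$ being $0$-smooth over $W^\infty$. Let $s$ be a section of $Q\to W^\infty$ along which the relative dimension is $r$.

After increasing $0$ and replacing $W^0$ by a basic étale cover, there is a smooth $W^0$-map $\mathbb B^r_{W^0}\to M^0$ with the following property. Its base change to $W^\infty$ factors through an étale map $\mathbb B^r_{W^\infty}\to Q$, and $s$ lifts along this étale map.

*Proof.* By (L2), we may work étale-locally on $W^\infty$. By Lemma 2, we may assume that $Q=\mathbb B^r_{W^\infty}$ and $s=0$. We are free to shrink this ball.

Choose atlases $P^0\to M^0$ and $R\to P^\infty\times_{M^\infty}Q$. The maps $R\to P^\infty$ and $R\to Q$ are smooth, and the second is surjective. Working locally, lift $s$ to $R$. Working locally again, replace $P^0$ and $R$ by quasi-compact open neighbourhoods of this lift that have étale coordinates
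$$y\colon P^0\to\mathbb B^t_{W^0},\qquad (y,y')\colon R\to\mathbb B^{t+t'}_{W^\infty},\qquad R\to\mathbb B^{t''}_Q .$$
Apply Lemma 2 to the last of these. After shrinking $Q$, the lift of $s$ extends to a section $\rho\colon Q\to R$.

By (L3), we can approximate $y\rho$ by some $\eta\in\mathcal O^+(\mathbb B^r_{W^i})^t$. Apply Lemma 2 to $Q\times_{W^\infty}R\to Q$ and the graph of $\rho$. If $\eta$ is close enough to $y\rho$, we obtain a $W^\infty$-map $\rho_1\colon Q\to R$ with $y\rho_1=\eta$ and $y'\rho_1=y'\rho$. Its graph lies in any prescribed neighbourhood of the graph of $\rho$. By Lemma 3, we may therefore assume that the composite $h\colon Q\xrightarrow{\rho_1}R\to Q$ is an automorphism.

The composite $Q\xrightarrow{\rho_1}R\to P^\infty$ lifts $\eta$ along the étale map $y$. By (L2), it comes from a map $\mathbb B^r_{W^i}\to P^i$ for large $i$. The resulting map $\mathbb B^r_{W^i}\to M^i$ becomes $Q\xrightarrow{h}Q\to M^\infty$ in the limit. It is therefore smooth for large $i$, and $h^{-1}s$ is the required lift. ∎

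## 4. A Newton lemma

Fix $n\ge0$ and put $m=n+3$. Let $\Gamma=\bigoplus_{j=0}^nK(\mathbb Z,j)^{a_j}$ be a simplicial abelian group of the indicated form, with bases $\Gamma_k=\mathbb Z^{r_k}$. Below, $\alpha\colon[l]\to[k]$ and $\beta\colon[l']\to[l]$ run through increasing injections with $k\le m$.

**Lemma 6.** Let $(A^k)_{k\le m}$ be a semi-cosimplicial $\mathcal O^+(S)$-algebra whose terms are $\varpi$-adically complete and $\varpi$-torsion-free. Assume that $\varpi^cH^j(A^\bullet)=0$ for $0<j<m$, and put $N=2c+1$. Let $F_\alpha\in A^k\langle x_1,\dots,x_{r_k}\rangle^{r_l}$ satisfy
$$F_{\mathrm{id}}=\mathrm{id},\qquad F_{\alpha\beta}=(\alpha_*F_\beta)\circ F_\alpha,\qquad F_\alpha\equiv\Gamma(\alpha)\pmod{\varpi^N}.$$
Then there are $\xi_k\in(A^k)^{r_k}$ such that $F_\alpha(\xi_k)=\alpha_*\xi_l$ for all $\alpha$.

*Proof.* We first treat the linear problem. Put $\bar A=A/\varpi^N$. The long exact sequence for multiplication by $\varpi^N$ shows that $\varpi^{2c}$ kills $H^j(\bar A)$ for $1\le j\le n+1$.

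For a semi-simplicial abelian group $L$, define a complex
$$C(L):\quad\prod_kL_k\otimes\bar A^k\xrightarrow{\ \delta\ }\prod_\alpha L_l\otimes\bar A^k\xrightarrow{\ \delta\ }\prod_{\alpha,\beta}L_{l'}\otimes\bar A^k$$
in degrees $0,1,2$ by
$$(\delta\xi)_\alpha=L(\alpha)\xi_k-\alpha_*\xi_l,\qquad(\delta\epsilon)_{\alpha,\beta}=L(\beta)\epsilon_\alpha+\alpha_*\epsilon_\beta-\epsilon_{\alpha\beta}.$$

Let $L^j_k$ be the group of integral $j$-cochains on $\Delta^k$, that is, of functions on the injections $\sigma\colon[j]\to[k]$. For $j\le m$, evaluation at $\mathrm{id}_{[j]}$ gives $H^0C(L^j)=\bar A^j$. Also $H^1C(L^j)=0$, because a cocycle $\epsilon$ is the boundary of $\xi_k(\sigma)=\epsilon_\sigma(\mathrm{id}_{[j]})$.

The group $K(\mathbb Z,j)_k$ consists of the $j$-cocycles on $\Delta^k$. So there are termwise split exact sequences
$$0\to K(\mathbb Z,j)\to L^j\to K(\mathbb Z,j+1)\to0 .$$
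For $j\le n$, they give $H^0C(K(\mathbb Z,j+1))=\ker(\bar A^{j+1}\to\bar A^{j+2})$, and then $H^1C(K(\mathbb Z,j))=H^{j+1}(\bar A)$. Hence $\varpi^{2c}$ kills $H^1C(\Gamma)$.

Now suppose that we have a family $\xi$ whose errors $\epsilon_\alpha=F_\alpha(\xi_k)-\alpha_*\xi_l$ are divisible by $\varpi^a$, with $a\geq N$. We can start with $\xi=0$ and $a=N$. Since $F_\beta-\Gamma(\beta)$ is divisible by $\varpi^N$,
$$F_{\alpha\beta}(\xi_k)=(\alpha_*F_\beta)(\alpha_*\xi_l+\epsilon_\alpha)\equiv\alpha_*(F_\beta(\xi_l))+\Gamma(\beta)\epsilon_\alpha\pmod{\varpi^{a+N}}.$$
This says that $\epsilon/\varpi^a$ is a $1$-cocycle of $C(\Gamma)$. Choose $\eta_k\in(A^k)^{r_k}$ with $\delta\eta\equiv\varpi^{2c}\epsilon/\varpi^a \bmod\varpi^N$.

The errors of $\xi-\varpi^{a-2c}\eta$ are then divisible by $\varpi^{a-2c+N}=\varpi^{a+1}$. Repeating this step gives a Cauchy sequence, whose limit is a solution. ∎

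## 5. The approximation theorem

An object over $X$ is *pointed* if it is given with a section.

**Lemma 7.** Let $n\ge1$. Let $Z$ be pointed and $n$-smooth over a quasi-compact space $X$. Let $P_0\to Z$ be a pointed smooth map, with $P_0$ being $0$-smooth over $X$. After an étale cover of $X$, there are a pointed simplicial object $G_\bullet$ over $Z$ and a pointed $Z$-map $G_0\to P_0$ such that:

1. every $G_k$ is $0$-smooth over $X$;
2. every map $\mu_k\colon G_k\to G(\partial\Delta^k)$ is smooth;
3. the tangent bundles $V_k$ of $G_k/X$ along the base point form a simplicial vector bundle whose normalised complex lies in degrees $0,\dots,n$.

If $n=1$, the Čech nerve of $P_0\to Z$ will do, and no cover is needed.

*Proof.* We maintain the following condition, which the Čech nerve satisfies by (F2):

$(*)$ $\mu_k$ is $(n-1-k)$-smooth for $k<n$, and is an isomorphism for $k\ge n$.

Let $\Lambda^k\subset\partial\Delta^k$ be the union of the facets containing the vertex $0$. For $k\ge1$, the map $\nu_k\colon G_k\to G(\Lambda^k)$ is $\mu_k$ followed by a base change of $\mu_{k-1}$. By $(*)$, it is $(n-k)$-smooth for $k\le n$ and an isomorphism for $k>n$.

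Suppose that $G_0,\dots,G_{k-1}$ are $0$-smooth. The map $G(\Lambda^k)\to G_0$ is a composite of base changes of the $\nu_j$ with $j<k$. By induction and (F2), $G(\Lambda^k)$ is $0$-smooth. So $G_k$ is $0$-smooth if $k\ge n$, and it is $(n-k)$-smooth if $k<n$.

It remains to prove the following. If $G_0,\dots,G_k$ are $\ell$-smooth, with $1\le\ell\le n-k$, then we can make them $(\ell-1)$-smooth while preserving $(*)$.

Fix $j\le k$. Choose an $(\ell-1)$-smooth atlas $P\to G_j$. After an étale cover of $X$, it is pointed. Define a pointed simplicial object $G'\to G$ by
$$G'_a=G_a\times_{\prod G_j}\prod P ,$$
where both products are formed over $Z$ and indexed by all monotone maps $[j]\to[a]$.

Each $G'_a\to G_a$ is $(\ell-1)$-smooth. So is the projection $G'_j\to P$ indexed by the identity, since it is a composite of base changes of $P\to G_j$. Thus $G_j'$ is $(\ell-1)$-smooth over $X$. Terms that were $\ell$-smooth or $(\ell-1)$-smooth remain so.

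A point of $G'(\partial\Delta^a)$ records lifts to $P$ exactly for the non-surjective maps $[j]\to[a]$. Hence $\mu'_a$ is a composite of a base change of $\mu_a$ and of base changes of $P\to G_j$, one for each surjection $[j]\to[a]$. Such surjections exist only if $a\le k$, and then $\ell-1\le n-1-a$. So $(*)$ is preserved.

Performing this for $j=0,\dots,k$ lowers $\ell$. After finitely many steps, (1) and (2) hold. Statement (3) holds because $\nu_k$ is an isomorphism for $k>n$. ∎

Now let $S'\to S$ be a v-cover of affinoid perfectoid spaces. Let $\mathcal Y$ be a v-sheaf on $\mathcal C_S$ with $\mathcal Y_{S'}\in\mathrm{Art}_n(S')$. Then $\mathcal Y$ is $n$-truncated, since its values are limits of $n$-truncated spaces. Let $T^\infty=\varprojlim T^i$ be a second copy of $S'$, written as in Lemma 1.

**Proposition 8.** Let $U^0$ be basic over $T^0$, and let $g\colon U^\infty\to\mathcal Y_{T^\infty}$ be smooth. For some $i$, there are a basic étale cover $X^i\to U^i$ and a map $g'\colon X^i\to\mathcal Y_{T^i}$ with the following properties.

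* **(a)** The base change of $g'$ to $T^i\times S'$ is smooth. It is étale if $n=0$ and $g$ is étale. It is an open immersion if $\mathcal Y_{S'}$ is a space and $g$ is an open immersion.
* **(b)** The base changes of $g$ and $g'$ to $T^\infty\times S'$ have the same image.

*Proof.* Put $n'=\max(n,1)$ and $m=n'+3$.

**Step 1: a presentation in the limit.** Start with $X^0=U^0$, and put $Z^0=\mathcal Y\times X^0$. Then $Z^\infty$ is $n'$-smooth over $X^\infty$ and is pointed by $g$. Apply Lemma 7 to the map
$$P_0=U^\infty\times_{T^\infty}X^\infty\longrightarrow Z^\infty$$
induced by $g$, with $P_0$ pointed by the diagonal. After replacing $X^0$ by a basic étale cover, using (L2), we obtain $G_\bullet$ and $V_\bullet$ over $X^\infty$.

Let $D_\bullet$ be the normalised complex of $V_\bullet$. Its terms are direct summands of the $V_k$. After a further cover, we may assume that each $D_j$ is free, of rank $a_j$. If the ranks are not constant, we treat finitely many open and closed pieces of $X^0$ separately. Put $r_k=\operatorname{rank}V_k$.

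**Step 2: a presentation at a finite level.** We construct, in degrees $\le m$:

* an $m$-hypercover $W^0_\bullet$ of $X^0$;
* a semi-simplicial object $Y^0_\bullet$ over $W^0_\bullet\times_{X^0}Z^0$, with $Y^0_k=\mathbb B^{r_k}_{W^0_k}$, such that each map
$$Y_k^0\longrightarrow M^0_k:=Y^0(\partial\Delta^k)\times_{W^0(\partial\Delta^k)}W^0_k$$
is smooth;
* a termwise étale map $\theta\colon Y^\infty_\bullet\to W_\bullet^\infty\times_{X^\infty}G_\bullet$ over $W_\bullet^\infty\times_{X^\infty}Z^\infty$;
* a section $s\colon W^\infty_\bullet\to Y^\infty_\bullet$ lifting the base point along $\theta$.

Here matching objects of $Y$ are formed over $Z$, and those of $W$ over $X$.

Suppose that this is done in degrees $<k$. Choose a basic étale cover $W_k^0$ of $W^0(\partial\Delta^k)$, or of $X^0\times S'$ if $k=0$.

Attaching the faces of $\partial\Delta^k$ one at a time shows that $M^0_k\to\mathcal Y\times W^0_k$ is a composite of base changes of the maps $Y^0_j\to M^0_j$ with $j<k$. Moreover, $\mathcal Y\times W^0_k\to W_k^0$ is smooth, because $W^0_k$ lies over $S'$. Hence $M_k^0$ is smooth over $W_k^0$.

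By (F1), $\theta$ induces an étale map $M_k^\infty\to W^\infty_k\times_{X^\infty}G(\partial\Delta^k)$. Put
$$Q=M_k^\infty\times_{G(\partial\Delta^k)}G_k .$$
Then $Q$ is smooth over $M^\infty_k$ and étale over $W_k^\infty\times_{X^\infty}G_k$. The map $s$ and the base point give a section of $Q\to W_k^\infty$. After refining $W_k^0$, Lemma 5 supplies $Y^0_k$, $\theta_k$ and $s_k$.

From now on the hypercover is fixed, up to base change in $i$. Let $c$ be its constant from Lemma 4, and put $N=2c+1$.

Let $q\colon W_0^\infty\to U^\infty\times S'$ be the structure map. The composite $Y_0^\infty\to G_0\to P_0\to U^\infty$ turns each section of $Y_0^\infty\to W_0^\infty$ into a map $u\colon W^\infty_0\to U^\infty\times S'$. It turns $s_0$ into $q$. By Lemma 3, $s_0$ has an open neighbourhood $E\subset Y_0^\infty$ such that every section with values in $E$ gives $u=q\circ h$ for some automorphism $h$.

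**Step 3: rescaling.** By the Dold–Kan correspondence,
$$V_k=\bigoplus_{[k]\twoheadrightarrow[j]}D_j,$$
and each block of a map $V(\alpha)$ is zero, an identity, or a differential of $D_\bullet$.

Multiply a basis of $D_j$ by $\varpi^{jb}$. This multiplies the matrices of the differentials by $\varpi^b$. For $b\gg0$, we therefore have
$$V(\alpha)\equiv\Gamma(\alpha)\pmod{\varpi^N\mathcal O^+},\qquad\text{where }\Gamma=\bigoplus_{j\le n'}K(\mathbb Z,j)^{a_j}.$$

Through the differential of $\theta_k$, these bases give matrices $\lambda_k\in \mathrm{GL}_{r_k}(\mathcal O(W_k^\infty))$. Choose $a\geq 0$ such that all $\varpi^a\lambda_k^{\pm1}$ are integral.

The face maps of $Y^0_\bullet$ are given by integral power series $\Phi_\alpha$. For $e\ge a$, define $\iota_k\colon\mathbb B^{r_k}_{W_k^\infty}\to Y_k^\infty$ by $\iota_k(x)=s_k+\varpi^e\lambda_kx$, and put
$$F_\alpha(x)=\varpi^{-e}(\alpha_*\lambda_l)^{-1}\bigl(\Phi_\alpha(s_k+\varpi^e\lambda_kx)-\alpha_*s_l\bigr).$$
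The constant term of $F_\alpha$ is $0$ and its linear term is $V(\alpha)$. Its higher coefficients lie in $\varpi^{e-3a}\mathcal O^+$. Fix $e\ge3a+N$ so large that $\iota_0$ has image in $E$. Then $F_\alpha\equiv\Gamma(\alpha)\bmod\varpi^N$.

This congruence, and the image of $\iota_0$, are unchanged by sufficiently small changes of the $s_k$ and $\lambda_k$. By (L3), we may replace them by elements that come from a finite level $i$. The constant terms of the $F_\alpha$ then need no longer vanish. By (L1), after increasing $i$, the following hold at level $i$: the $\lambda_k$ are invertible, the $\iota_k$ are integral, and $F_\alpha\equiv\Gamma(\alpha)\bmod\varpi^N$.

The $F_\alpha$ arise from the $\Phi_\alpha$ by affine changes of coordinates. They therefore satisfy the semi-simplicial identities.

**Step 4: solving.** By Lemma 4, the constant $c$ is valid at level $i$. So Lemma 6 applies to $A^\bullet=\mathcal O^+(W^i_\bullet)$. Composing its solution with $\iota$ gives a semi-simplicial section $W^i_\bullet\to Y^i_\bullet$. Since $Y^i_\bullet$ lies over $\mathcal Y$, we obtain a point of
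$$\varprojlim\mathcal Y(W^i_\bullet)=\mathcal Y(X^i).$$
This is $g'$.

**Step 5: comparison with $g$.** By the choice of $E$, the restriction of $g'$ to $W_0^\infty$ is isomorphic to $g\circ q\circ h$, with $h$ an automorphism. The space $W_0^\infty$ is an étale cover of $X^\infty\times S'$. Taking all pieces together, it is also an étale cover of $U^\infty\times S'$. This proves (b).

It also shows that $g'$ is smooth over $T^\infty\times S'$, and étale there if $n=0$ and $g$ is étale. Both properties then hold over $T^i\times S'$ for large $i$.

Finally, suppose that $\mathcal Y_{S'}$ is a space and $g$ is an open immersion. Then $G_\bullet$ is constant, and $D_0$ is the free tangent bundle of $U^\infty$. So we may take $X^0=U^0$.

By (b), we have $g'=g\circ h'$ over $T^\infty\times S'$, where $h'$ is an endomorphism of $U^\infty\times S'$ with $h'\circ q=u$. Since $q$ is surjective, a small enough choice of $E$ puts the graph of $h'$ in the neighbourhood that Lemma 3 attaches to the identity. Then $h'$ is an automorphism, and $g'$ is an open immersion in the limit.

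Over $T^i\times S'$, the diagonal of the étale map $g'$ is an open subspace of a qcqs space, and it becomes everything in the limit. By (L1), $g'$ is an étale monomorphism over $T^i\times S'$ for large $i$. ∎

## 6. Proof of Theorems A and B

**Proposition 9.** Let $S'\to S$ be a v-cover of affinoid perfectoid spaces, and let $\mathcal Y$ be a v-sheaf on $\mathcal C_S$.

1. If a map from $\mathcal Y$ to a space $U$ over $S$ becomes an open immersion (resp. étale) over $S'$, then it is an open immersion (resp. étale).
2. If $\mathcal Y_{S'}\in\mathrm{Art}_n(S')$, then $\mathcal Y\in\mathrm{Art}_n(S)$.
3. If $\mathcal Y_{S'}$ is a quasi-compact space, then so is $\mathcal Y_{S_1}$ for some étale cover $S_1\to S$.

*Proof.* **Open immersions.** An open subset of $U_{S'}$ whose two pullbacks to $U_{S'\times S'}$ agree is the preimage of an open subset $U^\circ\subset U$. The v-sheaves $\mathcal Y$ and $U^\circ$ are subsheaves of $U$ that agree v-locally, so they are equal. Consequently, any map of v-sheaves that becomes an open immersion over $S'$ is an open immersion.

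**Construction of an atlas.** Assume the hypothesis of (2), and write $T^\infty=\varprojlim T^i$ as in §5. Choose a jointly surjective family of smooth maps $g_\gamma\colon U_\gamma^\infty\to\mathcal Y_{T^\infty}$ from basic spaces. If $n=0$, choose them étale.

Let $V\to\mathcal Y_{S'}$ be a map from a quasi-compact space over $S'$. Over $T^\infty\times S'$, the images of the $g_\gamma$ pull back to an open cover of $T^\infty\times V$. Finitely many $\gamma$ suffice. For these, (L3) and Proposition 8 give maps $g'_\gamma\colon X^i_\gamma\to\mathcal Y_{T^i}$ with a common index $i$.

The $g'_\gamma$ are smooth over $T^i\times S'$, so their images pull back to open subsets of $T^i\times V$. By (b), these subsets cover in the limit. By (L1), they cover $T^i\times V$ for large $i$.

By Lemma 1, there are an étale cover $S_1\to S$ and an $S$-map $S_1\to T^i$. Put
$$X_V=\coprod_\gamma X^i_\gamma\times_{T^i}S_1 .$$
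This is a space over $S_1$, hence over $S$, and it maps to $\mathcal Y$. The base change of this map to $S'$ is the composite
$$X_V\times S'\to\mathcal Y_{S_1\times S'}\to\mathcal Y_{S'} .$$
It is smooth, and it is étale if $n=0$. Its image contains the image of $V$, because $S_1\times V\to V$ is an étale cover.

Let $V$ run through the quasi-compact open subspaces of an atlas of $\mathcal Y_{S'}$, and put $X=\coprod X_V$. We have obtained a space $X$ over $S$ and a map $X\to\mathcal Y$ that becomes a smooth surjection over $S'$. If $n=0$, it becomes an étale surjection.

**The étale case of (1).** Apply the construction with $n=0$. The composite $X\to U$ is étale by (S1). The diagonal of $\mathcal Y\to U$ is an open immersion by the first paragraph. So for every map $U'\to\mathcal Y$ from an object of $\mathcal C_S$, the sheaf $X\times_{\mathcal Y}U'$ is open in $X\times_UU'$. It surjects onto $U'$, because it does so v-locally. Thus $X\to\mathcal Y$ is surjective, and $\mathcal Y\to U$ is étale.

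**Proof of (2).** We use induction on $n$. Take a map $U/T\to\mathcal Y$, and consider the v-sheaf $F=X\times_{\mathcal Y}U$ on $\mathcal C_T$.

If $n=0$, then $F\to U$ is étale by (1). If $n\ge1$, then $F_{T\times S'}\in\mathrm{Art}_{n-1}(T\times S')$ by (F2). So $F\in\mathrm{Art}_{n-1}(T)$ by induction. The map $F\to U$ is smooth because it is so v-locally, and hence it is $(n-1)$-smooth by (F2).

In both cases the open image of $F$ is all of $U$, since this holds v-locally. So $X\to\mathcal Y$ is an atlas of the required kind.

**Proof of (3).** In the construction, take $V=\mathcal Y_{S'}$ and let the $g_\gamma$ be open immersions. The finitely many maps $X^i_\gamma\times_{T^i}S_1\to\mathcal Y_{S_1}$ are open immersions by Proposition 8(a) and the first paragraph. They cover $\mathcal Y_{S_1}$ and have quasi-compact intersections, since both statements hold v-locally. So $\mathcal Y_{S_1}$ is a qcqs smooth adic space. ∎

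**Lemma 10.** Let $X\to\mathcal X$ be a smooth surjection of étale sheaves. If $X$ and $X\times_{\mathcal X}X$ are v-sheaves, then so is $\mathcal X$.

*Proof.* Let $\mathcal X^v$ be the v-sheafification. Sheafification is left exact, so $X\times_{\mathcal X}X=X\times_{\mathcal X^v}X$. Since $X\to\mathcal X$ is surjective, $\mathcal X\to\mathcal X^v$ is a monomorphism.

It therefore suffices to show that a map $U/T\to\mathcal X^v$ factors through $\mathcal X$ if it does so after a v-cover $T'\to T$. The v-sheaf $F=X\times_{\mathcal X^v}U$ becomes smooth and surjective over $U_{T'}$. By Proposition 9, $F$ lies in $\mathrm{Art}_n(T)$ for some $n$. Then $F\to U$ is smooth and surjective, so it has sections étale-locally. Thus $U\to\mathcal X^v$ lifts étale-locally to $X$, and it factors through $\mathcal X$. ∎

*Proof of Theorem A.* Spaces are v-sheaves by §3. Suppose that $F$ is étale over a space $U$, and let $V\to F$ be a surjection from a space étale over $U$. Then $V\times_FV$ is open in $V\times_UV$. By Lemma 10, $F$ is a v-sheaf. Applying Lemma 10 to atlases now shows, by induction on $n$, that all objects of $\mathrm{Art}_n(T)$ are v-sheaves.

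The $\infty$-categories of v-sheaves on $\mathcal C_T$ satisfy v-descent in $T$, as the slices of any $\infty$-topos do. We have just seen that $\mathrm{Art}_n(T)$ is a full subcategory. By Proposition 9(2) and (F1), membership in it is v-local.

This proves (1) on affinoid perfectoid spaces. For general $T$, the category $\mathrm{Art}_n(T)$ is the limit of its values on the affinoids over $T$, so (1) follows. Part (2) is Proposition 9(3), together with the fact that étale covers of a strictly totally disconnected space split. ∎

*Proof of Theorem B.* Let $X\to\mathcal X$ be an $n$-smooth surjection from an adic space. Then $X$ is a v-sheaf on $\mathcal C_B$. The fibre of $X\times_{\mathcal X}X\to X$ over any $U/T\to X$ lies in $\mathrm{Art}_n(T)$, so it is a v-sheaf. Hence $X\times_{\mathcal X}X$ is a v-sheaf. By Lemma 10, $\mathcal X$ is a v-sheaf on $\mathcal C_B$. The statement for an arbitrary smooth $U\to S$ follows by gluing. ∎

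## 7. Proof of Corollary C

(1) The étale classifying stack $BG$ lies in $\mathrm{Art}_1(S)$. If $G$ is commutative, then $B^jG\in\mathrm{Art}_j(S)$, because the fibres of $S\to B^jG$ are étale-locally $B^{j-1}G$.

On perfectoid spaces, these stacks are the étale sheafifications of $T\mapsto K(G(T),j)$. By Theorem B they are v-sheaves, so they are also the v-sheafifications. This is the assertion.

(2) We may assume that $S$ is affinoid. We may also assume that the gerbe $\mathcal G$ becomes a classifying stack over a v-cover $S'$ that lies over a perfectoid field.

Let $G$ and $H$ be smooth adic groups over a perfectoid $S'$-space $T_0$. As a functor of $T\to T_0$, the mapping groupoid $\mathrm{Map}(BG_T,BH_T)$ in $\mathrm{Art}_1(T)$ is the étale sheafification of the action groupoid $[\mathrm{Hom}(G_T,H_T)/H(T)]$. By Theorem A, it is a v-sheaf.

The mapping stack between the corresponding v-stacks on perfectoid spaces is the v-sheafification of $[\mathrm{Hom}(G_T^\diamond,H_T^\diamond)/H(T)]$. Over $\mathbb Q_p$, the diamond functor is fully faithful on these smooth spaces [H2, §2]. So the two mapping stacks agree.

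Hence the descent datum of $\mathcal G_{S'}$ lifts to $\mathrm{Art}_1$. By Theorem A, $\mathcal G$ is the restriction of some $\mathcal Y\in\mathrm{Art}_1(S)$. An atlas of $\mathcal Y$ surjects onto $S$, so it has sections étale-locally.

(3) Apply Theorem A(2). Properness, in the sense of diamonds, and connectedness of geometric fibres are v-local conditions. Group structures descend by Theorem A(1). ∎

## 8. Families over the Fargues–Fontaine curve

Let $E$ be a non-archimedean local field with uniformiser $\pi$ and residue field $\mathbb F_q$. For a perfectoid space $T$ over $\mathbb F_q$, let $\mathrm{FF}_T$ be the relative Fargues–Fontaine curve [FS, §II.1].

**Theorem D.** Theorems A and B remain true when smooth spaces and stacks over $T$ are replaced by smooth spaces and stacks over $\mathrm{FF}_T$, with descent taken in $T$. For example, for every smooth rigid group $G$ over $E$, the étale $G$-torsors on $\mathrm{FF}_T$ form a v-stack in $T$.

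*Proof.* Read "space over $T$" as "quasi-separated smooth adic space over $\mathrm{FF}_T$". Read base change along $T'\to T$ as base change along $\mathrm{FF}_{T'}\to\mathrm{FF}_T$; this map is étale if $T'\to T$ is. Define basic spaces using balls over the standard affinoid charts $Y_{T,I}$ of the curve. Use $\pi$ as the pseudo-uniformiser on spaces. We check the inputs of §§2–3.

* (S1) and (S2) hold over any sousperfectoid base.
* The diamond of $\mathrm{FF}_T$ is $(T\times\operatorname{Spd}E)/\varphi^{\mathbb Z}$. Its formation preserves fibre products, cofiltered limits and v-covers in $T$. This gives (L1), (L2) and the descent of open subsets.
* (L3) holds because finite sums of terms $[a]\pi^j$, with $a$ coming from some $T^i$, are dense in $\mathcal O(Y_{T^\infty,I})$.
* In Lemma 4, adjoin also all $p$-power roots of $\pi$. The result is affinoid perfectoid [FS, §II.1.1], and it has the same functorial retraction. In the product argument, $Y_{T_c,I}$ is open and closed in $Y_{T,I}$.

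Lemma 1 concerns only the perfectoid base. All other arguments use spaces only through these inputs, so they apply unchanged. ∎
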